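# Weak-coupling perturbation theory is asymptotic in infinite-volume four-dimensional lattice Yang–Mills theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Wilson's lattice gauge theory on $\mathbb Z^4$ with any compact connected gauge group. We prove that the free energy, and the expectations of local gauge-invariant observables in periodic infinite-volume states, have asymptotic expansions to all orders in $1/\beta$. For groups such as $SU(N)$, the coefficients are the infinite-volume limits of the usual perturbative coefficients on twisted tori. We also prove that the plaquette correlation length exceeds every power of $\beta$.

## 1. Introduction

Let $G\subset U(N_c)$ be a compact connected Lie group of positive dimension, with Lie algebra $\mathfrak g$ and norm $|X|^2=\operatorname{tr}X^*X$. The Wilson measure on the four-dimensional torus of side $\Lambda$ is
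$$Z_\Lambda(\beta)^{-1}e^{-\beta S}\prod_e dU_e,\qquad S=\sum_p\varphi_p,\qquad \varphi_p=\operatorname{Re}\operatorname{tr}(1-U_p)=\tfrac12|U_p-1|^2 .$$
A *periodic state* is a weak limit point of these measures as $\Lambda\to\infty$ through even integers. An *observable* is a smooth gauge-invariant function of finitely many links, such as a product of Wilson loops.

Perturbation theory expands in $1/\beta$ at fixed $\Lambda$ and then takes $\Lambda\to\infty$ term by term. The infinite-volume theory takes the limits in the opposite order. Patrascioiu and Seiler [PS] stressed that for non-abelian $G$ it is unknown whether the two agree, even for the plaquette, and argued that they may not.

### Previous results

- Chatterjee [C1] found the $\log\beta$ term and the constant term of the free energy for $U(N_c)$, with error $o(1)$. Brennecke [Br] made the constant explicit. To my knowledge these are the best infinite-volume asymptotics for the non-abelian four-dimensional theory.
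- Bałaban [B2] proved ultraviolet stability, and Reisz [R] proved renormalizability as formal power series.
- Infinite-volume asymptotic expansions are known for spin models: the rotator [BFLLS], and $O(N)$ models in $d\ge3$ [GO]. These proofs use infrared bounds, which are not available for non-abelian gauge fields.
- Chatterjee [C2, Problem 5.1] asks for a proof that the plaquette correlation length is finite and that it diverges as $\beta\to\infty$. See [Sh] for recent work on the finiteness question.

### New results

**Theorem 1.** For every observable $f$ there are numbers $c_j(f)$ such that, for all $n$, all $\beta\ge2$ and every periodic state $\nu$ at $\beta$,
$$\Big|\nu(f)-\sum_{j=0}^n c_j(f)\beta^{-j}\Big|\le C_{f,n}\,\beta^{-n-1}.$$
Moreover, for a constant $\kappa_G$,
$$\lim_{\Lambda\to\infty}\frac{\log Z_\Lambda(\beta)}{\Lambda^4}=-\frac32\dim G\,\log\beta+\kappa_G+\sum_{j=1}^n\frac{6c_{j+1}(\varphi_p)}{j\,\beta^{j}}+O(\beta^{-n-1}).$$

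To identify the coefficients, let $\Gamma_1,\dots,\Gamma_4\in G$ be such that the maps $\operatorname{Ad}\Gamma_\mu$ commute and have no common nonzero fixed vector. For $SU(N_c)$, take $\Gamma_1,\Gamma_2$ to be the clock and shift matrices with determinant one, and $\Gamma_3=\Gamma_4=1$. Impose the twisted boundary condition $U_{e+\Lambda\hat e_\mu}=\Gamma_\mu U_e\Gamma_\mu^{-1}$.

The allowed momenta then stay at distance at least $c/\Lambda$ from zero, so the gauge orbit of $U\equiv1$ is a nondegenerate minimum. Let $\sum_jc_j(f;\Lambda)\beta^{-j}$ be the Laplace expansion of the expectation of $f$ about this orbit. These are the coefficients computed in high-order lattice perturbation theory, for example in [BBP].

**Theorem 2.** For every $j$ and $a>0$, $\;c_j(f;\Lambda)=c_j(f)+O(\Lambda^{-4+a})$ as $\Lambda\to\infty$ through powers of $3$.

Let $p_0$ be the $(2,3)$-plaquette at the origin, and define the inverse correlation length
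$$m(\nu)=-\limsup_{t\to\infty}t^{-1}\log\big|\operatorname{Cov}_\nu(\varphi_{p_0},\varphi_{p_0+t\hat e_1})\big| .$$

**Theorem 3.** For every $K$ and all sufficiently large $\beta$, every periodic state satisfies $m(\nu)\le\beta^{-K}$.

For periodic states, this proves the divergence part of Chatterjee's problem, with a superpolynomial rate. We make no claim that $m(\nu)>0$.

### Method

The starting point is an idea of Shapeev and Luskin [SL], who obtained volume-uniform low-temperature expansions for a one-dimensional crystal. They integrate out one layer of variables at a time and expand the normalized effective weight in the square root of the temperature. Each coefficient obeys an affine recursion. Its linear part is a Gaussian operator, and its source involves only lower orders. One estimate on the Gaussian operator therefore controls every order.

Here the layers are length scales. The Gaussian operator is power-bounded on actions and contracts observables (Sections 4 and 5).

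The remainder needs a different argument (Section 6). We measure how far the true law of the block field is from satisfying integration by parts for a truncated effective action. This defect grows at each step by a factor independent of the truncation order, so it stays negligible for $K\log\beta$ steps. Reflection positivity keeps the block curvature small along the way.

The block averages and their Gaussian theory adapt those of Bałaban [B1] and Gawędzki–Kupiainen [GK]. Combining integration by parts with a priori moment bounds goes back to [BFLLS].

## 2. Quasi-local functions and series

Put $\hbar=1/\beta$. Constants $C,c$ never depend on $\beta$, the state or the scale index $k$. The constants $C_0,C_1,C_*$ depend only on $G$. We write $\tau_x$ for translation, $d$ for the lattice exterior derivative, and $\langle e\rangle=1+\operatorname{dist}(e,0)$. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

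**Symmetries.** Fix an involutive automorphism $\mathsf c$ of $G$ that preserves $\operatorname{Re}\operatorname{tr}$ and acts as $-1$ on the centre of $\mathfrak g$. If $G$ is semisimple, take the identity. Otherwise take the Chevalley involution, which inverts a maximal torus.

*Invariant* means gauge-invariant and $\mathsf c$-invariant. Periodic states are $\mathsf c$-invariant, so it suffices to treat real invariant observables. Every construction below commutes with $\mathsf c$.

Let $\ell(g)=\chi(|g-1|/r_0)\log g$, with $r_0$ small. The map $\ell:G\to\mathfrak g$ is smooth and equivariant, and $\ell(g^{-1})=-\ell(g)$.

**Comb gauge.** The comb path from one site to another moves in directions $1,2,3,4$, in that order. Let $t_x$ be the holonomy along the comb path from $0$ to $x$, and put $\hat U_{xx'}=t_xU_{xx'}t_{x'}^{-1}$. Then $\hat U_e$ is a product of at most $C\langle e\rangle$ conjugated plaquette variables. Summing over those plaquettes,
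$$|\hat U_e-1|\le\sum_p|U_p-1|. \tag{1}$$

**Functions.** Let $\partial_ef\in\mathfrak g$ be the gradient of $f$ under $U_e\mapsto e^XU_e$. Let $\mathcal A$ be the algebra of functions $f(U,\hbar)$, $\hbar\in[0,1]$, that are continuous together with all their derivatives and have finite seminorms
$$\|f\|_r=\max_{j+n\le r}\ \sup\ \prod_i\langle e_i\rangle^r\,|\partial_\hbar^j\partial_{e_1}\cdots\partial_{e_n}f| .$$
Composition with $U\mapsto\hat U$ is continuous on $\mathcal A$, because $\hat U_e$ involves only links within distance $C\langle e\rangle$ of the origin.

**Series.** Write $U=e^A$. Give $A$ weight $1$ and $\hbar$ weight $2$. A *local series* is a formal power series in $(A,\hbar)$ whose coefficient kernels decay faster than any power in each edge argument. Its seminorms are the polynomially weighted suprema of these kernels.

We write $f_{(n)}$ for the part of weight $n$, and $O[n]$ for terms of weight at least $n$. The Taylor series, or *jet*, of $f\in\mathcal A$ at $(1,0)$ is a local series. Applied to functions, $O[n]$ refers to their jets. A family of functions or series indexed by $k$ is *tempered* if each seminorm is at most $C(1+k)^C$.

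If $R\in\mathcal A$ and $R=O[n]$, then for some $r=r(n)$,
$$|R(U,\hbar)|\le C\|R\|_r\Big(\sqrt\hbar+\sum_e\langle e\rangle^{-7}|U_e-1|\Big)^n. \tag{2}$$
Indeed, choose logarithms with $|A_e|\le C|U_e-1|$ and apply Taylor's theorem to $s\mapsto R(e^{sA},s^2\hbar)$.

A local series is gauge-invariant if invariance under $U_{xx'}\mapsto e^{\lambda_x}U_{xx'}e^{-\lambda_{x'}}$ holds as a formal identity, where $\lambda$ has weight $1$. Since the kernels decay rapidly, polynomially growing $\lambda$ may be substituted into this identity.

A *curvature polynomial* is a local series of a single weight that is invariant under $\operatorname{Ad}G$, under $\mathsf c$, and under $A\mapsto A+d\lambda$. It has no term linear in $A$, since $\operatorname{Ad}G$ and $\mathsf c$ have no common nonzero fixed vector. Substituting the linearized comb gauge gives $P(A)=\tilde P(dA)$, where the kernels of $\tilde P$ are rapidly decreasing and controlled by seminorms of $P$. The function
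$$P^\sharp(U,\hbar)=P(\ell(\hat U),\hbar)$$
is invariant, belongs to $\mathcal A$, and equals $P+O[n+1]$ if $P$ has weight $n$.

**Lemma 1.** Every invariant local series $f$ is uniquely a sum $\sum_n(\pi_nf)^\sharp$, with $\pi_nf$ a curvature polynomial of weight $n$. Each $\pi_n$ is linear and continuous, and $\pi_nf=f_{(n)}$ if $f=O[n]$.

*Proof.* The lowest-weight part of the invariance identity says that the lowest-weight part $P$ of $f$ is a curvature polynomial. Subtract the jet of $P^\sharp$ and repeat. ∎

We write $P^\circ$ for $P$ with its $A$-independent term removed.

## 3. The block map

Partition $\mathbb Z^4$ into blocks $\square_z=3z+\{-1,0,1\}^4$. In this section, let $t_x$ be the holonomy along the comb path from the centre of the block containing $x$ to $x$. Put $V_{xx'}=t_xU_{xx'}t_{x'}^{-1}$.

For a coarse edge $b=(z,z+\hat e_\mu)$, let $e_b$ be the central edge joining the two blocks. For $x\in\square_z$, the straight path from $x$ to $x+3\hat e_\mu$ consists of a part in the first block, a crossing edge, and a part in the second block. Call their $V$-holonomies $V^-_x,V^0_x,V^+_x$. With $\operatorname{av}$ the average over $x\in\square_z$, define $U'=\mathcal B(U)$ by
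$$U'_b=e^{\operatorname{av}\ell(V_x^-)}\;e^{\operatorname{av}\ell(V_x^0V_{e_b}^{-1})}\;V_{e_b}\;e^{\operatorname{av}\ell(V_x^+)}. \tag{3}$$
The *fluctuation variables* $W_i\in G$ are the $V_e$ for non-comb edges inside a block, and the $V_eV_{e_b}^{-1}$ for crossing edges $e\ne e_b$. We assign each one to the block in which its edge starts.

We need four properties.

**(B1) Covariance.** Under a gauge transformation $\gamma$, the field $U'$ is transformed by $z\mapsto\gamma_{3z}$, and each $W_i$ is conjugated by the value of $\gamma$ at its block centre. The map $\mathcal B$ commutes with block translations and with the reflections $x_\mu\mapsto-x_\mu$. For reflections, note that the combs are symmetric, and that the properties of $\ell$ make (3) change to its inverse when $b$ is reversed.

**(B2) Coordinates.** The map $U\mapsto(t,W,U')$ is a smooth finite-range bijection with smooth finite-range inverse, and it preserves product Haar measure. This is because, for fixed $W$, formula (3) is a two-sided translation of $V_{e_b}$.

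Let $\partial_i$ and $\partial_b$ be the derivatives in $W_i$ and $U'_b$ in these coordinates. It follows that each of their components is a smooth vector field $\sum_e m_e(U)\cdot\partial_e$ involving boundedly many links, with $\sum_e\partial_e\cdot m_e=0$. Invariant functions do not depend on $t$.

**(B3) Size.** Each of $|W_i-1|$, $|U'_b-V_{e_b}|$ and $|U'_{p'}-1|$ is at most a constant times a sum of boundedly many nearby terms $|U_p-1|$. This follows as in (1). Also, $V_{e_b}$ is the $U$-holonomy along the straight path between the two centres.

**(B4) Linearization.** For odd $L$, let $\square^L$ be the centred cube of side $L$, and put
$$(\mathsf A_LA)_\mu(z)=L^{-4}\sum_{x\in Lz+\square^L}\ \sum_{s=0}^{L-1}A_\mu(x+s\hat e_\mu).$$
By (3), the linearization $\mathsf B$ of $\mathcal B$ differs from $\mathsf A_3$ by a gradient. Hence $\mathsf B^k$ differs from $\mathsf A_L$ by a gradient when $L=3^k$. In particular, $d\mathsf B^kA$ is an average of fluxes of $dA$ through $L\times L$ squares.

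Write $U'=e^y$ and $W=e^w$. For $t=1$, the linearized inverse coordinate map has the form $A=Yy+Zw$, with $Y,Z$ of finite range. Linearizing (B3) gives, in $\ell^2$,
$$\|w\|\le C\|dZw\|. \tag{4}$$

## 4. The Gaussian theory

Define $Q_k$ by
$$\langle A',Q_kA'\rangle=\min\{\|dA\|^2:\mathsf B^kA=A'\}.$$
Let $\omega_\mu(\eta)=e^{i\eta_\mu}-1$, so that $d$ has Fourier symbol $\omega\wedge$.

**Lemma 2.** All derivatives of the symbol of $Q_k$ are bounded uniformly in $k$, and
$$c\,|\omega\wedge A'|^2\le\langle A',Q_k(\eta)A'\rangle\le C\,|\omega\wedge A'|^2 .$$
The minimizing curvature is $\mathsf F_kA'$, where for $L=3^k$ and every $r$,
$$|\mathsf F_k(x,z)|\le C_rL^{-2}\langle x/L-z\rangle^{-r}.$$

*Proof.* Both $\mathsf B^k$ and $\mathsf A_L$ send the gradient of a block-constant function to the corresponding coarse gradient. By (B4), we may therefore use the constraint $\mathsf A_LA=A'$.

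For $|\eta|_\infty\le4$ and $l\in\square^L$, put
$$\eta_l=\frac{\eta+2\pi l}{L},\qquad \kappa_l=L\omega(\eta_l),\qquad a_l=L^{-3}\sum_xA(x)e^{-i\eta_l\cdot x},\qquad F_l=\kappa_l\wedge a_l,$$
$$u_l=L^{-4}\sum_{x\in\square^L}e^{i\eta_l\cdot x},\qquad v_{l,\mu}=L^{-1}\sum_{s=0}^{L-1}e^{is\eta_{l,\mu}},\qquad \alpha_l=\operatorname{diag}_\mu(u_lv_{l,\mu}).$$
The constraint at momentum $\eta$ is $\sum_l\alpha_la_l=A'(\eta)$. With normalized integrals over $[-\pi,\pi]^4$,
$$\|dA\|^2=\int\sum_l|F_l|^2,\qquad dA(x)=L^{-2}\int\sum_le^{i\eta_l\cdot x}F_l. \tag{5}$$

We have $v_{l,\mu}\kappa_{l,\mu}=\omega_\mu(\eta)$ and $|\kappa_{l,\mu}|\ge c|l_\mu|$. Also, $u_l$ equals $\prod_\mu v_{l,\mu}$ times a phase with bounded derivatives. Thus every $\eta$-derivative of $\alpha_l$ is $O(\prod_\mu\langle l_\mu\rangle^{-1})$, while $|u_0|,|v_{0,\mu}|\ge c$. Put $RA'=\kappa_0\wedge\alpha_0^{-1}A'$, so that
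$$(RA')_{\mu\mu'}=\frac{(\omega\wedge A')_{\mu\mu'}}{u_0v_{0,\mu}v_{0,\mu'}}.$$

Eliminate $a_0$ using the constraint. Since $\alpha_l\kappa_l=u_l\omega$ and $R\omega=0$, we obtain
$$F_0+\sum_{l\neq0}T_lF_l=RA',\qquad T_l=R\,\alpha_l\,(\kappa_l\wedge)^*/|\kappa_l|^2 .$$
The solution of least norm is
$$F_0=\Big(1+\sum_{l\ne0}T_lT_l^*\Big)^{-1}RA',\qquad F_l=T_l^*F_0 .$$
It is admissible, because $T_l^*F_0$ lies in the range of $\kappa_l\wedge$. Hence $Q_k=R^*(1+\sum T_lT_l^*)^{-1}R$.

Every derivative of $T_l$ is $O(\langle l\rangle^{-1}\prod_\mu\langle l_\mu\rangle^{-1})$, which is summable over $\mathbb Z^4$. This proves the claims about $Q_k$. For $x\in\square^L$, the multiplier $A'\mapsto\sum_le^{i\eta_l\cdot x}F_l$ has uniformly bounded derivatives. It is periodic in $\eta$ because the minimizing curvature is unique. Integration by parts in (5) and block translation invariance give the kernel bound. ∎

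By (4) and Lemma 2, $D_k=Z^*Q_kZ\ge c$. Hence $D_k^{-1}$ has a rapidly decreasing kernel, uniformly in $k$. Let $H_ky$ minimize $Q_k$ among the fields $Yy+Zw$.

Minimizing in stages shows that $\mathsf F_{j,k}:=dH_j\cdots H_{k-1}$ is the scale-$3^j$ averaged flux of $\mathsf F_k$. Here $\mathsf F_{j,j}=d$. Consequently,
$$|\mathsf F_{j,k}(x,z)|\le C_rL^{-2}\langle x/L-z\rangle^{-r},\qquad L=3^{k-j}. \tag{6}$$

Let $\zeta_k$ be independent centred Gaussian fields with covariances $\hbar D_k^{-1}$. Define
$$(\mathcal M_kP)(y)=E\,P(H_ky+Z\zeta_k),\qquad \mathcal M_{j,k}=\mathcal M_{k-1}\cdots\mathcal M_j .$$

**Lemma 3.** Let $P$ be a curvature polynomial.

(a) For $L=3^{k-j}$ and $|x|_\infty\le L$, each seminorm of $(\mathcal M_{j,k}\tau_xP)^\circ$ is at most $CL^{-4}$ times a seminorm of $P$.

(b) The limit $\langle P\rangle_j=\lim_k(\mathcal M_{j,k}P)(0)$ exists. Moreover $\langle P\rangle_0=E\tilde P(\xi)$, where $\xi$ is the lattice Maxwell field: the centred Gaussian two-form whose covariance is $\hbar$ times the orthogonal projection onto $\overline{d\ell^2}$.

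*Proof.* We have
$$\mathcal M_{j,k}P(y)=E\,\tilde P\Big(\mathsf F_{j,k}y+\sum_{i=j}^{k-1}\mathsf F_{j,i}Z\zeta_i\Big).$$
By (6), each component of the $i$-th Gaussian summand has variance at most $C\hbar\,81^{-(i-j)}$. So all Wick contractions are bounded and converge as $k\to\infty$. Each uncontracted factor contributes a kernel (6). By symmetry there is no linear term, so a nonconstant term has at least two such factors. This proves (a) and the existence of the limit.

Since $\mathsf F_i^*\mathsf F_i=Q_i$, the operator $\mathsf F_iZD_i^{-1}Z^*\mathsf F_i^*$ is the orthogonal projection onto the range of $\mathsf F_iZ$. These ranges are mutually orthogonal by minimality, and the $i$-th contains $\mathsf F_i\mathsf B^iA-\mathsf F_{i+1}\mathsf B^{i+1}A$. For finitely supported $A$,
$$\|\mathsf F_k\mathsf B^kA\|\le C\|d\mathsf A_{3^k}A\|\to0 .$$
The projections therefore sum to the projection onto $\overline{d\ell^2}$. ∎

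## 5. The formal recursion

### 5.1 Integrating out one scale

Let $h(y,w,\hbar)=O[2]$ be an invariant local series, and put $\mathcal H=\sum_z\tau_zh$. Suppose that the $w$-Hessian $D$ of $\mathcal H_{(2)}$ satisfies $D\ge c$. Let $w^0(y)$ minimize $\mathcal H_{(2)}$, and let $\mathcal I^0$ be Gaussian expectation with mean $w^0(y)$ and covariance $\hbar D^{-1}$.

Let $J$ be the Haar density in exponential coordinates, with $J(0)=1$. Put $\mathcal V=\mathcal H-\mathcal H_{(2)}-\hbar\sum_i\log J(w_i)$. For a local series $f$, define
$$\mathcal I_{\mathcal H}f=\sum_{s\ge0}\frac{(-\hbar)^{-s}}{s!}\,\mathcal I^0(f;\underbrace{\mathcal V;\dots;\mathcal V}_{s}),$$
where the semicolons denote cumulants. This is the Laplace expansion of $\int fe^{-\mathcal H/\hbar}dW\big/\int e^{-\mathcal H/\hbar}dW$.

For $\mathfrak g$-valued local series $X_i$ whose seminorms decrease rapidly in $i$, put
$$\mathcal DX=\sum_i\big(X_i\cdot\partial_i\mathcal H-\hbar\,\partial_i\cdot X_i\big).$$

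**Lemma 4.**

(a) $\mathcal If$ is a local series in $(y,\hbar)$. Each of its seminorms is bounded by a seminorm of $f$ times a polynomial in seminorms of $h$. If $f=O[n]$, then $\mathcal If=\mathcal I^0f_{(n)}+O[n+1]$.

(b) On a periodic or twisted torus of side $M$, the corresponding finite-dimensional expansion differs from the restriction of $\mathcal If$ by $O(M^{-r})$, for every $r$ and in each weight. The error is measured by the sum of the absolute values of the coefficients, with constants as in (a).

(c) $\mathcal I$ preserves invariance and covariance, fixes series independent of $w$, and satisfies $\mathcal I\mathcal DX=0$. For an affine family $h_s$ with Hessians at least $c$,
$$\frac{d}{ds}\,\mathcal I_{\mathcal H_s}(\partial_b\mathcal H_s)=\partial_b\sum_z\tau_z\,\mathcal I_{\mathcal H_s}(\dot h_s). \tag{7}$$

(d) For every $N$ there is a polynomial field $X$, bounded as in (a), such that
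$$f=\mathcal If+\mathcal DX+O[N],\qquad X_{(0)}=D^{-1}\nabla_wf_{(1)} .$$

*Proof.* (a) The $s$-th cumulant is a sum over connected graphs. Each has at least $s$ lines, so no negative power of $\hbar$ remains. Each vertex $\mathcal V/\hbar$ raises the weight, so finitely many graphs contribute to a given weight. Sum the vertex positions along a spanning tree, using rapid decay, and bound the other lines by their suprema.

(b) The torus propagator is the sum of $D^{-1}$ over images, with factors $\operatorname{Ad}\Gamma_\mu$ in the twisted case. Using the Ad-invariance of the vertices, unfold each graph to $\mathbb Z^4$ along a spanning tree. The terms in which every remaining line uses the trivial image give $\mathcal If$. In each other term, some line or vertex kernel spans a distance at least $cM$.

(c) On a finite periodic torus, these statements follow from change of variables, integration by parts and differentiation in a Laplace integral. In particular, both sides of (7) equal $\mathcal I(\partial_b\dot{\mathcal H})-\hbar^{-1}\mathcal I(\partial_b\mathcal H;\dot{\mathcal H})$. Now let $M\to\infty$, using (b).

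(d) Put $\tilde w=w-w^0(y)$. Let $g$ have weight $n$ and degree $m\ge1$ in $\tilde w$, and take $X=m^{-1}D^{-1}\nabla_wg$. By Euler's identity, $g-\mathcal DX$ consists of terms of weight $n$ and degree $m-2$ in $\tilde w$, and terms of higher weight. Finitely many repetitions give $f=f'(y,\hbar)+\mathcal DX+O[N]$. Applying $\mathcal I$ shows that $f'=\mathcal If+O[N]$. ∎

### 5.2 Effective actions

Fix a truncation order $N\ge3$.

**Lemma 5.** There are curvature polynomials $P_{k,n}$ of weight $n$, for $2\le n\le N$, tempered in $k$, such that the actions
$$S_k=\sum_x\tau_x\sum_{n=2}^NP_{k,n}^\sharp$$
have weight-two part $\frac12\langle A,Q_kA\rangle$ and satisfy
$$\partial_eS_0=\partial_eS+O[N],\qquad \partial_bS_{k+1}=\mathcal I_k(\partial_bS_k)+O[N]. \tag{8}$$
On the right of the second identity, $S_k$ is written in the coordinates $(U',W)$, and $\mathcal I_k=\mathcal I_{S_k}$.

The sum defining $S_k$ is formal, but its derivatives are functions in $\mathcal A$.

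*Proof.* Obtain $P_{0,n}$ by applying Lemma 1 to the Wilson density. For the inductive step, we construct an invariant *density* for the next action by interpolation.

For $2\le n\le N$, let
$$h^n=\sum_{x\in\square_0}\tau_x\big(P_{k,2}^\sharp+\dots+P_{k,n}^\sharp\big),$$
regarded as a series in $(y,w)$, and let $\mathcal H^n=\sum_z\tau_zh^n$. The series $\bar w_i=\mathcal I_{\mathcal H^2}w_i$ is covariant, and its leading term is $w_i^0$. Define the invariant density
$$h^1=h^2(y,\bar w)+\sum_{i\text{ in }\square_0}\Big(\tfrac12|w_i-\bar w_i|^2+\hbar\log J(w_i)\Big),$$
and let $\mathcal H^1$ be its sum of translates. Under $\mathcal H^1$, the field $w-\bar w$ is exactly a centred Gaussian. Hence
$$\mathcal I_{\mathcal H^1}\partial_b\mathcal H^1=\partial_b\sum_z\tau_zh^2(y,\bar w).$$

Set $g^1=h^2(y,\bar w)$ and
$$g^n=g^{n-1}+\int_0^1\mathcal I_{(1-s)\mathcal H^{n-1}+s\mathcal H^n}\big(h^n-h^{n-1}\big)\,ds .$$
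All the Hessians here are convex combinations of $1$ and $D_k$. By Lemma 4(c), $g^n$ is invariant and
$$\partial_b\sum_z\tau_zg^n=\mathcal I_{\mathcal H^n}\partial_b\mathcal H^n .$$
Thus $P_{k+1,n}=(\pi_ng^N)^\circ$ satisfies (8).

It remains to prove the bounds. Put $\mathcal L_kP=\big(\mathcal M_k\sum_{x\in\square_0}\tau_xP\big)^\circ$. The quadratic parts of $\mathcal H^1$ and $\mathcal H^2$ have the same minimizer, so the weight-two part of $g^2-g^1$ is a constant multiple of $\hbar$. For $n\ge3$, Lemma 4(a) gives
$$g^n-g^{n-1}=\mathcal M_k\sum_{x\in\square_0}\tau_xP_{k,n}+O[n+1].$$
Therefore
$$P_{k+1,2}=\mathcal L_kP_{k,2},\qquad P_{k+1,n}=\mathcal L_kP_{k,n}+(\pi_ng^{n-1})^\circ\quad(n\ge3). \tag{9}$$
The first identity shows that the new quadratic form is $Q_{k+1}$. In the second, the source is polynomially bounded in terms of $P_{k,2},\dots,P_{k,n-1}$ alone.

The product $\mathcal L_{k-1}\cdots\mathcal L_j$ sums $L^4$ translates, where $L=3^{k-j}$. Each contributes $O(L^{-4})$ by Lemma 3(a), so these products are uniformly bounded. Solving (9) by variation of constants, and inducting on $n$, proves temperedness. ∎

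### 5.3 Effective observables

Let $f_j$ be an invariant local series at scale $j$, from a tempered family. Define $f_{k+1}=\mathcal I_kf_k$ for $k\ge j$. Put $R_{k,n}=(\pi_nf_k)^\circ$, and write $f_k|_{A=0}=\sum_ic_{k,i}\hbar^i$.

**Lemma 6.** For $n\le N$, $2i\le N$ and every $r$,
$$\|R_{k,n}\|_r+|c_{k+1,i}-c_{k,i}|\le C(1+k)^C\,81^{-(k-j)} .$$

*Proof.* Since $\mathcal I_k$ fixes constants,
$$R_{k+1,n}=(\mathcal M_kR_{k,n})^\circ+\sum_{n'<n}\big(\pi_n\mathcal I_kR_{k,n'}^\sharp\big)^\circ .$$
The linear operators in the sum have tempered bounds by Lemmas 4 and 5. Variation of constants, Lemma 3(a) and induction on $n$ give the first estimate. The increments of $c_{k,i}$ come from the constant terms of the series $\mathcal I_kR_{k,n}^\sharp$, which gives the second. ∎

## 6. The true measure

Let $E$ denote expectation in a periodic state. The state is translation-invariant and Gibbs. For each reflection $\theta:x_\mu\mapsto-x_\mu$, it is $\theta$-invariant and satisfies $E[f\,\theta f]\ge0$ for real local functions $f$ of the links in $\{x_\mu\ge0\}$. On an even torus, this positivity follows by conditioning on the links in the two reflection planes.

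Put $U_k=\mathcal B^k(U)$. Its law is translation-invariant. We write $X=\mathcal O(s)$ if $\|X\|_{L^q}\le C_qs$ for every finite $q$.

A *test function* is a continuous function with a continuous derivative in each link. Define the integration-by-parts defect
$$\varepsilon_k=\sup_e\ \sup_{\|\Phi\|_\infty\le1}\Big|E\big[(\hbar\,\partial_e\Phi-\Phi\,\partial_eS_k)(U_k)\big]\Big| .$$
It depends on $N$ through $S_k$.

Set $\sigma=\hbar^{0.3}$. In the next lemma we assume that, for a given $K$,
$$U_{k,p}-1=\mathcal O(\sigma)\qquad\text{for all }p\text{ and all }k\le K\log\beta. \tag{10}$$

**Lemma 7.** Assume (10), and let $k\le K\log\beta$.

(a) Let $f(U',W)$ and $f'(U')$ belong to tempered families in $\mathcal A$. Suppose they are unchanged by coarse gauge transformations with $\gamma_0=1$, and that $\mathcal I_kf=f'+O[N]$. Evaluate them at the coordinates of $U_k$. Then, for every test function $\Phi(U')$ with $|\Phi|\le1$,
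$$|E[\Phi\,(f-f')]|\le C_*\big(1+\|f_{(1)}\|_{10}\big)\,\varepsilon_k+C(1+k)^C\sigma^N .$$

(b) We have
$$\varepsilon_k\le C(\log\beta)^C\,\beta^{K\log C_0}\,\hbar^{0.3N}.$$

*Proof.* Apply the definition of $\varepsilon_k$ to the components of $m_e\Psi$, where $m_e$ is as in (B2). Since $\sum_e\partial_e\cdot m_e=0$, every test function $\Psi$ satisfies
$$|E[\hbar\,\partial\Psi-\Psi\,\partial S_k]|\le C_G\,\varepsilon_k\|\Psi\|_\infty,\qquad\partial\in\{\partial_i,\partial_b\}, \tag{11}$$
with $C_G$ depending only on $G$.

(a) Take $X$ from Lemma 4(d), and make it a function by substituting $y=\ell(U')$ and $w=\ell(W)$. Put $\Theta=\sum_i\langle i\rangle^{10}|X_i|^2$, and let $\Theta_0$ be its value at $U'=W=1$, $\hbar=0$. Multiply $X$ by $\chi(\Theta/(1+\Theta_0))$.

This leaves the jet of $X$ unchanged and preserves temperedness. It also gives
$$\sum_i\|X_i\|_\infty\le C_G(1+\Theta_0)^{1/2}\le C_G'\big(1+\|f_{(1)}\|_{10}\big), \tag{12}$$
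because $X_{(0)}=D_k^{-1}\nabla_wf_{(1)}$. The constant in (12) is independent of $N$ and $k$. The remainder $R=f-f'-\mathcal DX$ is tempered and is $O[N]$.

Let $\gamma(U')$ be the coarse gauge transformation taking $U'$ to its comb gauge $\hat U'$. It has $\gamma_0=1$. Write $\gamma_i$ for its value on the block of $i$, and put
$$\hat W_i=\gamma_iW_i\gamma_i^{-1},\qquad \hat X_i=\operatorname{Ad}(\gamma_i)^{-1}X_i(\hat U',\hat W).$$
Since $\gamma$ is independent of $W$ and $S_k$ is invariant, $\mathcal D\hat X=(\mathcal DX)(\hat U',\hat W)$. Consequently,
$$f-f'=\mathcal D\hat X+R(\hat U',\hat W).$$
As $\partial_i\Phi=0$, (11) and (12) bound $E[\Phi\,\mathcal D\hat X]$ by the first term claimed. By (B3), (1) and (10), we have $\hat W_i-1=\mathcal O(\sigma)$ and $\hat U'_b-1=\mathcal O(\langle b\rangle\sigma)$. Thus (2) bounds the remainder by the second term.

(b) The Gibbs property gives exact integration by parts for the Wilson action. The modulus of $\partial_e(S-S_0)$ is gauge-invariant, so (8), (1) and (2) give $\varepsilon_0\le C\sigma^N$.

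Let $b$ start at the origin. Use (11) with $\Psi=\Phi(U')$. Then apply (a) to the components of $f=\partial_bS_k$ and $f'=\partial_bS_{k+1}$. Here $f_{(1)}$ is determined by $Q_k$, so it is bounded independently of $N$ and $k$. We obtain
$$\varepsilon_{k+1}\le C_0\,\varepsilon_k+C(1+k)^C\sigma^N,$$
with $C_0\ge2$ depending only on $G$. Iterating proves (b). ∎

Under (10), we can therefore make $\varepsilon_k$ smaller than any prescribed power of $\hbar$ by choosing $N$ large. We now prove (10).

**Proposition 8.** For every $K$, we have $U_{k,p}-1=\mathcal O(\hbar^{0.31})$, uniformly in $p$ and in $k\le K\log\beta$.

*Proof.* **Step 0: the first scale.** We use the chessboard estimate [FILS]. It states that, on an even torus, a function $g\ge0$ of the links of a unit hypercube satisfies $Eg\le(E\prod_xg_x)^{1/\Lambda^4}$, where the $g_x$ are its reflected copies. Each plaquette lies in four hypercubes, so
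$$Ee^{\beta\varphi_p/8}\le\big(Z_\Lambda(\beta/2)/Z_\Lambda(\beta)\big)^{1/\Lambda^4}\le C\beta^{2\dim G}.$$
For the last inequality, bound the numerator by $1$, and restrict all links in the denominator to $|U_e-1|\le\sqrt\hbar$. Hence $U_p-1=\mathcal O(\sqrt{\hbar\log\beta})$, which proves the case $K=0$.

By (B3), one block step multiplies $\max_p\|U_{k,p}-1\|_{L^q}$ by at most some $C_1\ge2$, independent of $q$. Put $\delta=0.01/\log C_1$. The proposition for $K$ then implies (10) for $K+\delta$. Since $\delta$ is fixed, it suffices to show that (10) improves to the exponent $0.31$ on the same range of $k$.

Assume (10), and put $A=\ell(\hat U_k)$. By (1),
$$A_e=\mathcal O(\langle e\rangle\sigma),\qquad (dA)_p=\ell(\hat U_{k,p})+\mathcal O(\langle p\rangle^2\sigma^2). \tag{13}$$

**Step 1: the field equation nearly holds.** Let $\psi=\partial S_k$, where $\partial$ is a component of $\partial_e$. Testing against $\psi^{2n-1}$ gives
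$$E\psi^{2n}\le(2n-1)\hbar\,\|\partial\psi\|_\infty\,E\psi^{2n-2}+\varepsilon_k\|\psi\|_\infty^{2n-1}.$$
The suprema are at most $C(\log\beta)^C$. For a given $q$, choose $N$ large. Lemma 7(b) and induction on $n$ then yield $\|\psi\|_{L^q}\le C\sqrt\hbar\,(\log\beta)^C$.

The modulus of $\partial_eS_k$ is gauge-invariant, and its weight-one part is $(Q_kA)_e$. Apply (2), centred at $e$, to $\partial_eS_k-(Q_k\ell(\cdot))_e$ at the configuration $\hat U_k$. Since $\sigma^2\le\sqrt\hbar$,
$$\|(Q_kA)_e\|_{L^q}\le C\langle e\rangle^2\sqrt\hbar\,(\log\beta)^C. \tag{14}$$
This statement does not involve $N$, so it holds for every $q$.

**Step 2: the curvature varies slowly.** By Lemma 2, $Q_k\omega=0$ and $Q_k+\omega\omega^*\ge c|\omega|^2$. Hence, for large $\rho$,
$$\omega_\mu\,(\omega\wedge)=\mathsf G_1Q_k+\mathsf G_2\,(\omega\wedge),$$
where
$$\mathsf G_1=\omega_\mu\big(1-\chi(\rho|\eta|)\big)(\omega\wedge)(Q_k+\omega\omega^*)^{-1},\qquad \mathsf G_2=\omega_\mu\,\chi(\rho|\eta|).$$
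The derivatives of $\mathsf G_1$ up to order seven are $O(\rho^{16})$. The corresponding kernels therefore satisfy
$$|\mathsf G_1(x)|\le C\rho^{16}\langle x\rangle^{-7},\qquad|\mathsf G_2(x)|\le C\rho^{-5}\langle x/\rho\rangle^{-7}.$$
Apply this convolution identity to the bounded field $A$. For $|x|\le2$, (13) and (14) give
$$\|dA(x+\hat e_\mu)-dA(x)\|_{L^q}\le C\big(\rho^{16}\sqrt\hbar\,(\log\beta)^C+\sigma/\rho+\rho\sigma^2\big).$$
Taking $\rho=\hbar^{-0.01}$, we obtain
$$dA(\hat e_\mu)-dA(-2\hat e_\mu)=\mathcal O(\hbar^{0.31}). \tag{15}$$

**Step 3: reflection positivity removes the constant part.** Fix $\mu\ne\mu'$, and let $\theta$ reverse $x_\mu$. Define transporters by
$$T_0=U(0,\hat e_\mu),\qquad T_{j+1}=T_j\,U_j(\hat e_\mu,2\hat e_\mu)\,U_j(2\hat e_\mu,3\hat e_\mu).$$
A link of $U_j$ depends only on the original links within the union of its two cubes of side $3^j$. So $T_k$ depends only on links in $\{x_\mu\ge0\}$. By (B3) and induction,
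$$T_k-U_k(0,\hat e_\mu)=\mathcal O(k\sigma).$$

Let $p$ be the $(\mu,\mu')$-plaquette based at $\hat e_\mu$, and put $\Xi=\operatorname{Ad}(T_k)\,\ell(U_{k,p})$. This too depends only on links in $\{x_\mu\ge0\}$. Reflection commutes with $\mathcal B$ and reverses the orientation of $p$. By (13), up to errors $\mathcal O((1+k)\sigma^2)$,
$$\Xi=(dA)_{\mu\mu'}(\hat e_\mu),\qquad\theta\Xi=-(dA)_{\mu\mu'}(-2\hat e_\mu).$$
Thus (15) gives $\Xi+\theta\Xi=\mathcal O(\hbar^{0.31})$.

Let $X$ be a component of $\Xi$, and let $n$ be odd. Reflection positivity gives $E[X^n\,\theta X^n]\ge0$. With Hölder's inequality, it follows that
$$2EX^{2n}\le E(X^n+\theta X^n)^2\le n^2\,\|X+\theta X\|_{L^{2n}}^2\,\big(2\|X\|_{L^{2n}}\big)^{2n-2}.$$
Hence $\Xi=\mathcal O(\hbar^{0.31})$. Finally, $|g-1|\le|\ell(g)|+C|g-1|^2$ for $g\in G$, so $U_{k,p}-1=\mathcal O(\hbar^{0.31})$. Translation invariance covers all other plaquettes. ∎

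## 7. Proof of Theorem 1

We prove a version that starts at any polynomial scale, for use in Section 9.

**Proposition 9.** Fix $K$ and $n$. Let $(f_j)$ be a tempered family of invariant functions in $\mathcal A$. There are tempered numbers $c_i^{(j)}$ such that, for $j\le K\log\beta$,
$$Ef_j(U_j)=\sum_{i=0}^nc_i^{(j)}\hbar^i+O\big((1+j)^C\hbar^{n+1}\big).$$
If $f_j=O[2n]$, the sum equals $\langle(f_j)_{(2n)}\rangle_j$.

*Proof.* Fix $j$, and let $k_*=j+\lceil(n+2)\log\beta\rceil$. Run the recursion of Section 5.3 from the jet of $f_j$. Let $f_k^*\in\mathcal A$ be the function $\sum_{n'\le N}(\pi_{n'}f_k)^\sharp$ for $k>j$, and put $f_j^*=f_j$.

By Proposition 8, Lemma 7 applies at all scales up to $k_*$. Choose $N$ large, depending on $K$ and $n$. Then, for $j\le k<k_*$ and test functions with $|\Phi|\le1$,
$$\Big|E\big[\Phi(U_{k+1})\big(f_k^*(U_k)-f_{k+1}^*(U_{k+1})\big)\big]\Big|\le C\hbar^{n+2}. \tag{16}$$
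Sum over $k$ with $\Phi=1$. The total error is $O(\hbar^{n+1})$.

By Lemma 6, the limits $c_i^{(j)}=\lim_kc_{k,i}$ exist and are tempered in $j$. The same lemma gives, uniformly in the configuration,
$$f_{k_*}^*=\sum_{2i\le N}c_i^{(j)}\hbar^i+O(\hbar^{n+1}).$$
This proves the expansion. If $f_j=O[2n]$, its lowest part evolves by $\mathcal M_k$, which proves the last claim. ∎

Taking $j=0$ proves the first part of Theorem 1 for large $\beta$. For bounded $\beta$ the inequality is trivial. Asymptotic coefficients are unique, so they do not depend on $n$ or on the sufficiently large $N$ used.

The limiting free energy is convex in $\beta$. Wherever it is differentiable, its derivative is $-6\nu(\varphi_p)$. We have $c_0(\varphi_p)=0$. The projection in Lemma 3(b) has rank three on the six two-form components, so by symmetry its diagonal entries are $1/2$. Thus $c_1(\varphi_p)=\frac14\dim G$. Integrating the expansion of the derivative proves the second part. ∎

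## 8. Proof of Theorem 2

The hypothesis on the $\Gamma_\mu$ forces $G$ to be semisimple, so $\mathsf c$ is the identity. Fix $j$. Take $N\ge2j+2$ large enough that $c_j(f)=\lim_kc_{k,j}$. Fix a small $a'>0$, and choose $k$ so that $M=\Lambda/3^k$ lies in $[\Lambda^{a'},3\Lambda^{a'})$.

The block map preserves the twisted boundary condition. In the finite-dimensional Laplace integral, integrate out the fluctuation variables $k$ times. This gives formal actions $S_i^\Lambda$ and observables $f_i^\Lambda$ on tori of side $\Lambda/3^i$, for $i\le k$. We discard constants in the actions. The quadratic part of $S_i^\Lambda$ is the restriction of that of $S_i$, because quadratic minimization acts on each momentum separately.

**Comparison with the infinite lattice.** Let $|\cdot|_1$ be the sum of the absolute values of the coefficients of a polynomial. Restrict $S_i$ to twisted fields, summing its density over one period. For $n\le N$, put
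$$\Delta_{i,n}=|(S_i^\Lambda-S_i)_{(n)}|_1 .$$
Then $\Delta_{0,n}=0$ and $\Delta_{i,2}=0$. Temperedness gives $|(S_i)_{(n)}|_1\le C\Lambda^5$.

The weight-$n$ part of the next action is the Gaussian expectation of the current weight-$n$ part, plus a polynomial expression in lower parts. That expression is built from products, the coordinate change and Gaussian expectations. In each fixed weight, these operations are bounded in $|\cdot|_1$ uniformly in $i$ and $\Lambda$. By Lemma 4(b) and (8), as long as the lower differences are at most $1$,
$$\Delta_{i+1,n}\le C\Delta_{i,n}+C\Lambda^C\sum_{n'<n}\Delta_{i,n'}+C_r\Lambda^{-r}\qquad\text{for every }r .$$
The last term is justified because every torus involved has side at least $\Lambda^{a'}$.

Since $C^k$ is at most a fixed power of $\Lambda$, induction on $n$ gives $\Delta_{i,n}=O(\Lambda^{-r})$ for every $r$. The differences $f_i^\Lambda-f_i$, in weights at most $2j$, obey the same triangular inequality with additional sources $C\Lambda^C\Delta_{i,n}$. So they are also $O(\Lambda^{-r})$ for every $r$.

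**The last integral.** It remains to expand the expectation of $f_k^\Lambda$ under $S_k^\Lambda$ on the torus of side $M$. Use the gauge slice $d^*A=0$ with its Jacobian. By the twist and Lemma 2, both $Q_k$ on this slice and the linearized Faddeev–Popov operator $d^*d$ are at least $cM^{-2}$. There are $O(M^4)$ variables, and each relevant weight of the action has norm at most $CM^4(1+k)^C$.

The coefficient of $\hbar^j$ in this expectation is therefore a linear functional of the observable with norm at most $CM^C(1+k)^C$. The exponent does not depend on $a'$. The functional leaves constants unchanged, so Lemma 6 gives
$$|c_j(f;\Lambda)-c_j(f)|\le CM^C(1+k)^C\,81^{-k}+O(\Lambda^{-4})\le C\Lambda^{-4+C'a'},$$
with $C'$ independent of $a'$. Choose $a'<a/C'$. ∎

## 9. Proof of Theorem 3

Put $\varphi=\varphi_{p_0}$ and $b(t)=\operatorname{Cov}(\varphi,\tau_{t\hat e_1}\varphi)$, and let $\theta$ reverse $x_1$. The form $\operatorname{Cov}(\theta f,g)$ is positive semidefinite on functions of the links in $\{x_1\ge0\}$, and $\theta\varphi=\varphi$. Cauchy–Schwarz gives $b(t)^2\le b(0)b(2t)$. Iterating,
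$$|b(t)|\le b(0)\,e^{-m(\nu)t}. \tag{17}$$

Choose $L=3^j\in[\beta^{K+1},3\beta^{K+1})$, and let $\Psi=\varphi_{p_0+10\hat e_1}(U_j)$. This is a bounded function of the links in $\{x_1\ge L\}$. Cauchy–Schwarz for reflection in the plane $x_1=L$ gives
$$\operatorname{Cov}(\varphi,\Psi)^2\le C\,b(2L). \tag{18}$$

We now bound the left side from below. Let $f_k^*$ be the functions constructed in Proposition 9 from $f_0=\varphi$, with $n$ large. Since $\Psi$ is a function of $U_{k+1}$ for every $k<j$, (16) gives
$$\operatorname{Cov}(\varphi,\Psi)=\operatorname{Cov}(f_j^*(U_j),\Psi)+O(\hbar^3L^{-4}).$$
By Lemma 6, the family $g_j=L^4\big(f_j^*-f_j^*|_{U=1}\big)$ is tempered. It is $O[2]$, with weight-two part $L^4(\mathcal M_{0,j}\varphi_{(2)})^\circ$.

Apply Proposition 9 at scale $j$ to $g_j$, $\Psi$ and $g_j\Psi$. Use the identity
$$\mathcal M_{0,j}\big(P\cdot(P'\circ\mathsf B^j)\big)=(\mathcal M_{0,j}P)\,P'$$
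and Lemma 3(b). The result is
$$\operatorname{Cov}(\varphi,\Psi)=\operatorname{Cov}\big(\tfrac12|\xi_{p_0}|^2,\tfrac12|\bar\xi|^2\big)+O\big(\hbar^3L^{-4}(\log\beta)^C\big). \tag{19}$$
Here $\bar\xi$ is the averaged flux of the Maxwell field through the $L\times L$ squares belonging to the coarse plaquette $p_0+10\hat e_1$.

For each colour, the covariance of $\xi_{p_0}$ and $\xi_{p_0+x}$ is $-\hbar(\nabla_2^2+\nabla_3^2)\mathcal G(x)$. Here $\mathcal G$ is the Green function of the Laplacian on $\mathbb Z^4$, and $\nabla_\mu^2$ is a centred second difference. These second differences agree with the second derivatives of $(4\pi^2|x|^2)^{-1}$ up to $O(|x|^{-5})$ [La, §1.5]. The covariance is therefore
$$\frac{\hbar}{\pi^2|x|^4}\Big(1-\frac{2(x_2^2+x_3^2)}{|x|^2}\Big)+O(\hbar|x|^{-5}).$$

Every plaquette contributing to $\bar\xi$ has $9L\le x_1\le11L$ and $|x_2|,|x_3|,|x_4|\le2L$. In this region the covariance is at least $c\hbar L^{-4}$. The weights in $\bar\xi$ are positive and sum to $L^2$. By Wick's rule and (19),
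$$\operatorname{Cov}(\varphi,\Psi)\ge c\,\hbar^2L^{-4}$$
for large $\beta$. Combining this with (17) and (18) gives $e^{-2m(\nu)L}\ge c\hbar^4L^{-8}$. Hence
$$m(\nu)\le C\,\frac{\log\beta}{L}\le\beta^{-K}$$
for large $\beta$. ∎
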